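\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Surgery at a fixed curvature scale]{Mean curvature flow with surgery at a fixed curvature scale for mean convex hypersurfaces in $\mathbb{R}^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a smooth mean curvature flow with surgery starting from any closed, embedded hypersurface in $\R^{n+1}$ with positive mean curvature, for every $n \geq 2$. All surgeries take place where the mean curvature lies between $H_1$ and $C H_1$. Here, $H_1$ is any sufficiently large number, and $C$ does not depend on $H_1$. The surgeries shrink the enclosed region and preserve noncollapsing and $k$-convexity. This removes the two-convexity hypothesis from the existence theorems of Huisken-Sinestrari, Brendle-Huisken, and Haslhofer-Kleiner.
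\end{abstract}
\maketitle

\section{Introduction}

Surgery allows one to continue a geometric flow to the end without ever leaving the class of smooth objects with bounded curvature. The method goes back to the work of Hamilton \cite{Hamilton2} and Perelman \cite{Perelman} on the Ricci flow. For the mean curvature flow, Huisken and Sinestrari \cite{HS} carried it out for two-convex hypersurfaces of dimension $n \geq 3$. Mean convex surfaces in $\R^3$ were treated by Brendle and Huisken \cite{BH}, and independently by Haslhofer and Kleiner \cite{HK3}, whose proof covers embedded two-convex hypersurfaces of any dimension.

If the hypersurface is merely mean convex, a region of high curvature may be modeled on $S^{n-m} \times \R^m$ with $m \geq 2$, and there is no neck to cut. This case has recently been approached by perturbation. Sz\'ekelyhidi \cite{Sz} proved that, after small isotopies at finitely many times, a mean convex flow has only spherical and nondegenerate cylindrical singularities. Daniels-Holgate, Hershkovits, and Sz\'ekelyhidi \cite{DHS} showed that it suffices to perturb the initial hypersurface. By work of Sun, Wang, and Xue \cite{SWX}, passing through such a singularity has the topological effect of a surgery. These flows do become singular, however, and the scale at which a singularity begins to look nondegenerate depends on the perturbation.

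In this paper we show that the quantitative picture of \cite{BH}, with a smooth flow and three comparable curvature thresholds, holds for all mean convex hypersurfaces. Fix integers $2 \leq k \leq n$. By a domain we mean a compact region in $\R^{n+1}$ with smooth boundary, possibly disconnected or empty. We denote the principal curvatures of its boundary by $\lambda_1 \leq \hdots \leq \lambda_n$. A domain is called \emph{$\alpha$-pinched} if, at each boundary point, we have $H>0$ and $\lambda_1+\hdots+\lambda_k \geq \alpha H$, and the inscribed radius and the outer radius are at least $\frac{\alpha}{H}$.

\begin{theorem}
\label{main}
There is a constant $\alpha_0(n)>0$ such that, for each $\alpha \in (0,\alpha_0]$, we can find constants $\Gamma$ and $C$, depending only on $n$ and $\alpha$, for which the following holds. Let $\Omega_0 \subset \R^{n+1}$ be an $\alpha$-pinched domain which satisfies $\alpha \ell^{-1} \leq H \leq \ell^{-1}$ for some $\ell>0$. Let
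\[H_1 \geq \Gamma \ell^{-1}, \qquad H_2 = \Gamma H_1, \qquad H_3 = 10 H_2.\]
Then there are times $0<t_1<\hdots<t_N$, with $N \leq C (\ell H_1)^2$, and a family of $\alpha$-pinched domains $\Omega_t$ which starts at $\Omega_0$, ends with $\Omega_{t_N+} = \emptyset$, and has the following properties:
\begin{itemize}
\item[(i)] Away from the times $t_j$, the hypersurfaces $M_t = \partial \Omega_t$ move smoothly by mean curvature and satisfy $H<H_3$. The maximum of $H$ on $M_{t_j-}$ is equal to $H_3$.
\item[(ii)] We have $\Omega_{t_j+} \subset \Omega_{t_j-}$, and $H \leq H_2$ on $M_{t_j+}$.
\item[(iii)] The domains $\Omega_{t_j-}$ and $\Omega_{t_j+}$ coincide near every point of $M_{t_j-}$, and near every point of $M_{t_j+}$, at which the mean curvature is at most $H_1$.
\item[(iv)] Up to diffeomorphism, $\Omega_{t_j-}$ is obtained from $\Omega_{t_j+}$ by attaching finitely many handles of index at most $k-1$.
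\item[(v)] If $K_t$ denotes the level set flow of $\Omega_0$, then $K_{t+C\ell/H_1} \subset \Omega_t \subset K_t$ for all $t$.
\end{itemize}
\end{theorem}

Every closed, embedded hypersurface with $\lambda_1+\hdots+\lambda_k>0$ satisfies the hypotheses for some $\alpha$ and $\ell$. In particular, the case $k=n$ covers all mean convex hypersurfaces, and no perturbation of the initial data is needed. For $k=2$, statement (iv) says that a surgery amounts topologically to cutting necks and discarding balls; the case $n=k=2$ is the setting of \cite{BH}. For $k \geq 3$, we know of no earlier construction with properties (i)--(iii). We point out that our surgery does not insert a fixed model cap, and that $\Gamma$ is obtained by a compactness argument and is not explicit.

Let us describe the surgery. Rescale so that $H_2$ is a dimensional constant, and let $u$ be the arrival time of the level set flow of the domain on which we want to operate. Roughly speaking, we replace this domain by $\{u \geq \varphi\}$. The function $\varphi$ equals a large constant $\Lambda$ where the curvature is high, and it decreases to $0$ over a very long range of curvature scales. Where $\varphi=\Lambda$, the level set flow has had time to approach an ancient solution. As a result, $u$ has bounded Hessian there, and the trace of the Hessian over any $k$-plane is negative, with bounds that depend only on $n$. These two conditions survive mollification and small perturbations, and they force every regular level set to be $k$-convex and noncollapsed. A quantitative transversality argument then produces a level set of bounded curvature. No information about the shape of the singular set is required.

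The main difficulty lies in the region where $\varphi$ is not constant. At the curvature scales in question, the time between two surgeries is negligible. A piece of the hypersurface may therefore be modified a very large number of times before the flow can regularize it. We show that these modifications add up to a change of the time parameter, plus an error which tends to $0$ as $\Lambda \to \infty$. It follows that this region, too, is close to an ancient solution, and so it satisfies better estimates than the ones we assumed. The principle of letting an improvement in the noncollapsing constant pay for the errors of the surgery is taken from \cite{BH}. The induction by contradiction follows \cite{Perelman} and \cite{HK3}.

Section \ref{overview} contains the definition of the surgery and the statements of the auxiliary results. In Section \ref{persistence.section}, we deduce Theorem \ref{main} from them. Their proofs occupy Sections \ref{proof.hessian} -- \ref{proof.improvement}.

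Several other ideas are borrowed. We rely throughout on White's theory of mean convex flows \cite{White1}, \cite{White2}, in the local form due to Haslhofer and Kleiner \cite{HK1}, which builds on the noncollapsing theorem of Andrews \cite{Andrews}. The Hessian of the arrival time was studied by Colding and Minicozzi \cite{CM}. Bamler, Schulze, and Wang \cite{BSW} mollify the arrival time and perturb it to a Morse function. This yields a smooth resolution of the flow, which no longer solves the equation; our proof of (iv) uses the same device. The handle decomposition of $\Omega_0$ which results from (iv) is not new; see Sha \cite{Sha} and Wu \cite{Wu}, and compare \cite{White3}. The patching of local perturbations in Section \ref{proof.transversality} is Donaldson's \cite{Donaldson}, and (v) is proved by the barrier argument of Lauer \cite{Lauer}.

\section{Overview of the surgery and the auxiliary results}

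\label{overview}

The results of this section are listed in the order in which their constants are fixed. We write $D$ for derivatives in $\R^{n+1}$, $\nabla$ for covariant derivatives on a hypersurface, and $\nu$ for the outward unit normal. Hessians are measured in the operator norm. Mean curvature flow preserves the $\alpha$-pinching condition (see \cite{Andrews}, \cite{HK1}), and this condition implies $|A|^2 \leq n\alpha^{-2} H^2$. The evolution equation for $H$ therefore gives:
\begin{equation}
\label{doubling}
\text{if $H \leq h$ initially, the flow is smooth with $H \leq 2h$ for $t \leq \tfrac{\alpha^2}{4nh^2}$.}
\end{equation}

The level set flow of an $\alpha$-pinched domain $\Omega$ consists of the sets $\{u \geq t\}$, where the arrival time $u: \Omega \to [0,\infty)$ is a Lipschitz function vanishing exactly on $\partial \Omega$ (see \cite{ES}). We often use the comparison with spheres: if $\{u \geq t\}$ contains a ball of radius $R$, then $\{u \geq t+t'\}$ contains the concentric ball of radius $\sqrt{R^2-2nt'}$. In particular, the boundary of $\{u \geq t\}$ is $\{u=t\}$. A point is regular if $u$ is smooth near it with $Du \neq 0$. Geometric quantities at such a point refer to the level set through it. We put $\rho = |Du| = H^{-1}$ at regular points, and $\rho=0$ at singular points.

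By an \emph{ancient solution} we mean a smooth mean curvature flow of closed, possibly noncompact, $\alpha$-pinched regions in $\R^{n+1}$ which is defined for $t \in (-\infty,0]$. It is normalized if the origin is a boundary point at time $0$ and $H(0,0)=1$. The next two theorems collect the known results that we need.

\begin{theorem}[cf. Haslhofer-Kleiner \cite{HK1}, Section 1]
\label{hk}
Let $u$ be the arrival time of an $\alpha$-pinched domain.
\begin{itemize}
\item[(a)] The singular set has measure zero. If $\{u \geq t\}$ contains a ball of radius $r$ which touches $\{u=t\}$ at $x$, then $x$ is regular and $H(x) \leq \frac{n}{r}$. The set $\{u \geq t\}$ satisfies the $\alpha$-pinching inequalities at each regular boundary point.
\item[(b)] If $u(x)=t$ and $0<r \leq \min\{\rho(x),\sqrt{t}\}$, then the flow is smooth in $B_{cr}(x) \times (t-c^2r^2,t]$, and $|\nabla^m A| \leq C_m r^{-1-m}$ there. The constants $c$ and $C_m$ depend only on $n$, $\alpha$, and $m$. The same holds on ancient solutions, with $r = H^{-1}$.
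\item[(c)] Consider a sequence of such flows and regular points $x_i$ with $u(x_i)/\rho(x_i)^2 \to \infty$, and rescale by $\rho(x_i)^{-1}$ around $(x_i,u(x_i))$. Then a subsequence converges in $C^\infty_{loc}$ on $\R^{n+1} \times (-\infty,0]$ to a normalized ancient solution. The set of normalized ancient solutions is compact in the same topology.
\end{itemize}
\end{theorem}

\begin{theorem}[\cite{HK1}; \cite{HK2}; \cite{BLL}, Corollary 3.4]
\label{ancient}
The time slices of an ancient solution are convex, and their union is $\R^{n+1}$. If $\lambda_1+\hdots+\lambda_{k-1}$ vanishes somewhere at time $0$, the solution is a shrinking cylinder $S^{n-k+1} \times \R^{k-1}$. The inscribed radius is at least $\frac{1}{H}$ everywhere. Finally, Hamilton's Harnack inequality $\partial_t H + 2 \nabla_V H + A(V,V) \geq 0$ holds for all tangent vectors $V$.
\end{theorem}

The statement about the inscribed radius is the version for ancient solutions of Brendle's estimate \cite{Brendle}. It is the reason why the constant $C_0$ in the next result is independent of $\alpha$.

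\begin{proposition}[Hessian Estimate]
\label{hessian}
Every ancient solution satisfies $\lambda_1+\hdots+\lambda_k \geq \frac{1}{2n} H$. Moreover, there are constants $C_0 = C_0(n) \geq 1$ and $\eta = \eta(n,\alpha) \in (0,1)$ with the following property. If $u$ is the arrival time of an $\alpha$-pinched domain, then $\rho$ is continuous. On the open set $G = \{\rho^2 < \eta u\}$, the function $u$ is locally of class $C^{1,1}$ and $|Du|=\rho$. Almost everywhere on $G$, we have
\[|D^2 u| \leq C_0, \qquad \tr_P D^2 u \leq -C_0^{-1} \quad \text{for every $k$-plane $P \subset \R^{n+1}$.}\]
\end{proposition}

We define $\alpha_0 = (4nC_0^2)^{-1}$, and fix $\alpha \in (0,\alpha_0]$ for the rest of the paper.

The estimate in Theorem \ref{hk}(b) degenerates at time $0$. A gradient bound for the initial hypersurface prevents this.

\begin{proposition}[Curvature Estimate up to the Initial Time]
\label{local}
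Let $\Omega$ be an $\alpha$-pinched domain with $|\nabla A| \leq \beta H^2$, and let $u$ be its arrival time. There are positive constants $\kappa$ and $C_m$, depending only on $n$, $\alpha$, $\beta$, and $m$, such that:
\begin{itemize}
\item[(a)] If $\{u \geq t\}$ contains a ball of radius $R$, if $y \in \Omega$ has distance at most $\kappa R$ from this ball, and if $u(y) \leq t+\kappa R^2$, then $\rho(y) \geq \kappa R$.
\item[(b)] At each regular point, $|\nabla^{m+1} A| \leq C_m H^2 (H+u^{-1/2})^m$ for all $m \geq 0$.
\end{itemize}
\end{proposition}

The following result takes the place of the construction of a cap.

\begin{proposition}[Uniform Transversality]
\label{transversality}
There are constants $s_0 = s_0(n) \in (0,\frac{1}{4})$ and $C = C(n,\alpha)$ with the following property. Let $u$ be the arrival time of an $\alpha$-pinched domain, let $b \in \R$, and let $S$ be a compact set whose $10$-neighborhood lies in $G$. Then there is a $C^{1,1}$ function $p$, supported in the $3$-neighborhood of $S$ and smooth near each regular point, such that $|p|+|Dp| \leq \frac{1}{2}$ and the function $f = u-b+p$ satisfies:
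\begin{itemize}
\item[(a)] $|D^2 f| \leq 2C_0$ and $\tr_P D^2 f \leq -(2C_0)^{-1}$ for every $k$-plane $P$, almost everywhere on $G$.
\item[(b)] $f$ is smooth near $S$, and $|f|+|Df| \geq s_0$ on $S$.
\item[(c)] $|D^3 f| \leq C$ on $S$ and on $\supp p \cap \{\rho \geq 1\}$.
\end{itemize}
\end{proposition}

We can now define the surgery. It depends on a single large parameter $\Lambda$. Since Theorem \ref{main} is invariant under scaling, we may work with the thresholds
\[H_1 = e^{-3\Lambda^2}, \qquad H_2 = \frac{2nC_0}{s_0}, \qquad H_3 = 10H_2,\]
and put $\Gamma = H_2/H_1$. We also put $T_* = \frac{\alpha^2}{4nH_2^2}$. Note that $T_*$ is independent of $\Lambda$.

Let $\Omega$ be a nonempty $\alpha$-pinched domain with $H \leq H_2$, and let $u$ be its arrival time. Let $T$ be the first time at which the smooth flow of $\Omega$ has $\max H = H_3$, and let $\Omega^- = \{u \geq T\}$. By (\ref{doubling}), we have $T \geq T_*$. We consider the compact sets
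\[L = \{T \leq u \leq T+2\Lambda\}, \qquad S = \{|u-T-\Lambda| \leq 1, \ \rho \leq 1\}.\]
The function $\sigma_0(x) = \Lambda + \inf_{y \in L} (\rho(y)+|x-y|)$ is positive and $1$-Lipschitz on $\R^{n+1}$. Using a Whitney partition of unity, we choose a smooth function $\sigma$ with $\frac{1}{2} \sigma_0 \leq \sigma \leq 2\sigma_0$ and $|D^m \sigma| \leq C(n,m) \sigma^{1-m}$. We fix a smooth function $\chi: \R \to [0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and define
\[g(r) = \Lambda \, \chi(\Lambda^{-2} \log r), \qquad \varphi = g(\sigma), \qquad \theta = T+\varphi.\]
Thus $\varphi=\Lambda$ where $\sigma \leq e^{\Lambda^2}$, and $\varphi=0$ where $\sigma \geq e^{2\Lambda^2}$. For $m=1,2,3$, we have
\begin{equation}
\label{cutoff}
|g'(r)| \leq \frac{C(n)}{\Lambda r}, \qquad |D^m \theta| \leq \frac{C(n)}{\Lambda \sigma^m}, \qquad |D\theta| \leq C(n) \, e^{-\Lambda^2}.
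\end{equation}

Suppose that $R \geq 1$, and that $x \in L$ satisfies $u(x) \geq \Lambda-1$ and $\rho(x) \leq R$. If $\Lambda$ is large, depending on $n$, $\alpha$, and $R$, then
\begin{equation}
\label{core}
B_{10R}(x) \subset G, \quad \text{and on this ball $\rho \leq 11C_0R$ and $\varphi=\Lambda$.}
\end{equation}
Indeed, as long as a radial segment in this ball stays in $G$, we have $\rho \leq 11C_0R$ and $u \geq \Lambda-1-110C_0R^2$ along it. So the segment cannot reach $\partial G$. Moreover, $\sigma \leq 2(\Lambda+11R)$ on the ball. In particular, Proposition \ref{transversality} applies to $S$ with $b=T+\Lambda$, and the resulting function $p$ satisfies
\begin{equation}
\label{support}
\rho \leq 11C_0 \quad \text{and} \quad \varphi=\Lambda \quad \text{near $\supp p$.}
\end{equation}

\begin{definition}
\label{surgery}
With this notation, let $w = u-\theta+p$. The $\Lambda$-surgery replaces $\Omega^-$ by $\Omega^+ = \{x \in \Omega: w(x) \geq 0\}$.
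\end{definition}

We write $\nu^+$, $A^+$, $H^+$ for the geometric quantities of $\partial \Omega^+$. The function $\rho$ always refers to $u$.

\begin{theorem}[Properties of Surgery]
\label{properties}
If $\Lambda$ is large, depending on $n$ and $\alpha$, the following statements hold:
\begin{itemize}
\item[(a)] $\Omega^+$ is a domain contained in $\Omega^-$, and $\partial \Omega^+ = \{w=0\} \subset L$.
\item[(b)] Up to diffeomorphism, $\Omega^-$ is obtained from $\Omega^+$ by attaching finitely many handles of index at most $k-1$.
\item[(c)] There is a constant $\beta_1 = \beta_1(n,\alpha)$ with the following property. Let $R \geq 1$, and suppose that $\Lambda$ is also large depending on $R$. At each point $x \in \partial \Omega^+$ with $\rho(x) \leq R$, the domain $\Omega^+$ satisfies the $\alpha$-pinching inequalities, $H^+ \leq H_2$, and $|\nabla A^+| \leq \beta_1 (H^+)^2$.
\end{itemize}
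\end{theorem}

Where $\rho$ is large, $\partial \Omega^+$ is very nearly a level set of $u$. We will need the error to be small compared with the time between two surgeries.

\begin{proposition}[The Transition Region]
\label{transition}
Suppose in addition that $|\nabla A| \leq \beta H^2$ on $\partial \Omega$, and that $\Lambda$ is large depending on $n$, $\alpha$, and $\beta$.
\begin{itemize}
\item[(a)] We have $\sigma \geq c \rho$ on $L$, where $c = c(n,\alpha,\beta)>0$.
\item[(b)] If $\Omega^-$ contains a closed ball of radius at least $\alpha H_1^{-1}$, then $\Omega^+$ and $\Omega^-$ coincide in a neighborhood of this ball.
\item[(c)] Let $s,R \geq 1$, and let $x \in \partial \Omega^+ \setminus \supp p$ satisfy $\rho(x) \geq s/R$. Rescale space by $s^{-1}$ and time by $s^{-2}$, and put $\tau = T_* s^{-2}$. Then, at the point $x$, we have $|\nabla A| + \tau^{1/2} |\nabla^2 A| \leq C$ and
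\begin{align*}
|\nu^+-\nu| + |A^+-A| &\leq C\Lambda^{-1} \tau, \\
|\nabla A^+| &\leq |\nabla A| + C\Lambda^{-1} \tau \, (1+|\nabla^2 A|).
\end{align*}
Here, $C = C(n,\alpha,\beta,R)$, and $A$ and $A^+$ are regarded as bilinear forms on $\R^{n+1}$.
\end{itemize}
\end{proposition}

It remains to understand the combined effect of many surgeries.

\begin{definition}
\label{blowup}
Fix $\beta$. A domain is \emph{$\beta$-controlled} if it is $\alpha$-pinched and satisfies $H \leq H_2$ and $|\nabla A| \leq \beta H^2$. A \emph{chain} with parameter $\Lambda$ is a finite sequence of nonempty $\beta$-controlled domains $\Omega^{(0)},\hdots,\Omega^{(j)}$ such that $\Omega^{(l+1)} = (\Omega^{(l)})^+$ for $l<j$. The objects associated with $\Omega^{(l)}$ are denoted by $u_l$, $\rho_l$, $T_l$, $\sigma_l$, $\theta_l$, $p_l$.

A \emph{blow-up sequence} consists of chains with parameters $\Lambda_i \to \infty$ and arbitrary lengths $j=j_i$, together with points $x_i \in \R^{n+1}$, times $\bar{t}_i \geq 0$, and scales $s_i \to \infty$ such that
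\[s_i^{-2} \, (T_0+\hdots+T_{j-1}+\bar{t}_i) \to \infty.\]
We put $X_i = s_i^{-1} (\{u_j \geq \bar{t}_i\}-x_i)$. The sequence is \emph{normalized} if $u_j(x_i)=\bar{t}_i$ and $\rho_j(x_i)=s_i$.
\end{definition}

\begin{theorem}[Canonical Neighborhood Theorem]
\label{canonical}
Every normalized blow-up sequence has a subsequence along which $X_i$ converges in $C^2_{loc}$ to the time $0$ slice of a normalized ancient solution. The limit is unchanged if $\bar{t}_i$ is replaced by times $\bar{t}_i' \in [0,\bar{t}_i]$ with $\bar{t}_i-\bar{t}_i' = o(s_i^2)$.
\end{theorem}

\begin{proposition}[Improved Gradient Estimate]
\label{improvement}
There is a constant $\beta_2 = \beta_2(n,\alpha)$ such that, for every normalized blow-up sequence, the hypersurfaces $\partial X_i$ satisfy $\limsup_{i \to \infty} |\nabla A|(0) \leq \beta_2$.
\end{proposition}

The induction in the next section closes because neither $\beta_1$ nor $\beta_2$ depends on $\beta$.

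\section{The Persistence Theorem and the proof of Theorem \ref{main}}

\label{persistence.section}

Let $\Omega_0$ be as in Theorem \ref{main}, rescaled so that $H_1 = e^{-3\Lambda^2}$. Then $\ell H_1 \geq \Gamma \geq \Lambda$. Let $K_t$ be the level set flow of $\Omega_0$. Since $H \geq \alpha \ell^{-1}$ on $\partial \Omega_0$, every ball in $\Omega_0$ has radius at most $n\alpha^{-1} \ell$. Hence the arrival time of any $\alpha$-pinched domain contained in $\Omega_0$ satisfies
\begin{equation}
\label{macro}
\rho \leq n\alpha^{-2} \ell.
\end{equation}
In particular, the arrival time of $\Omega_0$ is at most $n\alpha^{-2} \ell \, \dist(\cdot,\partial \Omega_0) \leq n^2\alpha^{-3} \ell^2$.

Let $t_0 = \frac{\alpha^2 \ell^2}{8n}$. By (\ref{doubling}), the flow $K_t$ is smooth with $H \leq 2\ell^{-1} \leq H_2$ for $t \leq 2t_0$. By (\ref{macro}) and Theorem \ref{hk}(b), there is a constant $\beta_0 = \beta_0(n,\alpha)$ such that
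\begin{equation}
\label{beta0}
|\nabla A| \leq \beta_0 H^2 \quad \text{at all regular points of $\partial K_t$ with $t \geq t_0$.}
\end{equation}
We now fix $\beta = \max\{\beta_0,\beta_1,\beta_2\}+1$. Then $\Omega^{(0)} := K_{t_0}$ is $\beta$-controlled, and $T_0 \geq t_0$. As long as $\Omega^{(j)}$ is nonempty and $\beta$-controlled, we define
\[t_{j+1} = t_j+T_j, \qquad \Omega^{(j+1)} = (\Omega^{(j)})^+.\]
We put $\Omega_t = K_t$ for $t \leq t_0$, and $\Omega_t = \{u_j \geq t-t_j\}$ for $t_j<t<t_{j+1}$. Accordingly, $\Omega_{t_{j+1}-} = (\Omega^{(j)})^-$ and $\Omega_{t_{j+1}+} = \Omega^{(j+1)}$.

\begin{lemma}[cf. Lauer \cite{Lauer}]
\label{sandwich}
Let $\delta = n\alpha^{-2} \ell H_1^{-1}$. If $\Lambda$ is large, then $K_{t+\delta} \subset \Omega_t \subset K_t$ for as long as $\Omega_t$ is defined.
\end{lemma}

\textbf{Proof.}
The second inclusion holds because the level set flow preserves inclusions and surgery shrinks the domain. For the first one, we claim that $K_{t+\delta}+y \subset \Omega_t$ for all $|y| \leq H_1^{-1}$. This is true at $t=0$ by the choice of $\delta$. It is preserved between surgeries, since a translate of a level set flow is a level set flow. It is preserved at a surgery by Proposition \ref{transition}(b). \\

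\begin{theorem}[Persistence Theorem]
\label{persistence}
Suppose that $\Lambda$ is sufficiently large, depending only on $n$ and $\alpha$. If $\Omega^{(0)},\hdots,\Omega^{(j)}$ are nonempty and $\beta$-controlled, then $\Omega^{(j+1)}$ is $\beta$-controlled.
\end{theorem}

\textbf{Proof.}
If not, there are parameters $\Lambda_i \to \infty$, initial domains with scales $\ell_i$, indices $j=j_i$, and points $x_i \in \partial \Omega^{(j+1)}$ such that $\Omega^{(0)},\hdots,\Omega^{(j)}$ is a chain, but one of the required inequalities fails at $x_i$. Let $s_i = \rho_j(x_i)$. After passing to a subsequence, we are in one of three cases.

\textit{Case 1:} The sequence $s_i$ is bounded. This contradicts Theorem \ref{properties}(c).

\textit{Case 2:} We have $s_i \to \infty$ and $s_i/\ell_i \to 0$. Put $\bar{t}_i = u_j(x_i)$. Since $\bar{t}_i \geq T_j$ and $T_0 \geq \frac{\alpha^2 \ell_i^2}{8n}$, this defines a normalized blow-up sequence. We rescale by $s_i^{-1}$ around $x_i$. By Theorem \ref{canonical}, we may assume that $X_i$ converges to the final slice $X$ of a normalized ancient solution.

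We first show that $\Omega^{(j+1)}$ also converges to $X$ in $C^2_{loc}$. By (\ref{cutoff}) and the bound for $p_j$, the rescaled function $\theta_j-p_j$ has oscillation $o(1)$ on bounded sets. So, on any bounded set, $\Omega^{(j+1)}$ lies between two sets of the form $\{u_j \geq u_j(0) \pm o(1)\}$. The larger set converges to $X$ by Theorem \ref{canonical}. The smaller one contains any given compact subset of the interior of $X$ for large $i$, by comparison with spheres. Hence, if $y_i \in \partial \Omega^{(j+1)}$ and $y_i \to y$, then $y \in \partial X$. Proposition \ref{local}(a) shows that $\rho_j(y_i)$ is bounded away from $0$, and so $y_i \notin \supp p_j$ by (\ref{support}). The level set of $u_j$ through $y_i$ has an outer ball of definite radius, and in the limit this ball is disjoint from the interior of $X$. Therefore $\nu(y_i)$ converges to the normal of $X$ at $y$. By Proposition \ref{transition}(c), the same is true for $\nu^+(y_i)$, and $|A^+|+|\nabla A^+|$ is bounded at $y_i$. Thus $\partial \Omega^{(j+1)}$ is locally a single graph over $\partial X$, and converges to it in $C^2_{loc}$.

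The set $X$ is convex. At the origin, it has $H=1$, $\lambda_1+\hdots+\lambda_k \geq \frac{1}{2n}$, and inscribed radius at least $1$. Since $\alpha \leq \frac{1}{4n}$, the domain $\Omega^{(j+1)}$ satisfies the $\alpha$-pinching inequalities at $x_i$ when $i$ is large. Propositions \ref{transition}(c) and \ref{improvement} give $|\nabla A^+| \leq (\beta_2+o(1)) (H^+)^2$ at $x_i$. Finally, in the original scale, $H^+(x_i) = (1+o(1)) s_i^{-1} \leq H_2$. This contradicts the choice of $x_i$.

\textit{Case 3:} The ratio $s_i/\ell_i$ is bounded away from $0$. Then $s_i H_1 \to \infty$. By Proposition \ref{transition}(a) and (\ref{support}), the functions $\varphi$ and $p$ vanish near $x_i$. So $x_i$ is a boundary point of the $\alpha$-pinched domain $\Omega_{t_{j+1}-}$, with mean curvature $s_i^{-1} \leq H_1$. The inscribed ball of radius $\alpha s_i$ at $x_i$ survives the surgery by Proposition \ref{transition}(b), and the outer radius cannot decrease. Thus only the gradient bound can fail at $x_i$.

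We rescale by $s_i^{-1}$ around $(x_i,t_{j+1})$. By (\ref{macro}), the interval $[t_0,t_{j+1})$ has length bounded from below after rescaling. On this interval, both $\Omega_t$ and $K_t$ contain the inscribed ball at $x_i$. By Proposition \ref{local}(a), both flows have bounded curvature in a fixed ball around the origin. The rescaled value of $H_1$ tends to infinity. Hence, by Proposition \ref{transition}(b), no surgery changes $M_t$ in this ball. It follows that, along a subsequence, both flows converge smoothly in a backward parabolic neighborhood of the origin. Since $\delta/s_i^2 \to 0$, Lemma \ref{sandwich} shows that the two limits agree. Now (\ref{beta0}) gives $|\nabla A| \leq (\beta_0+o(1)) H^2$ at $x_i$, a contradiction. This proves Theorem \ref{persistence}. \\

We can now finish the proof of Theorem \ref{main}. Fix $\Lambda = \Lambda(n,\alpha)$ so large that Theorem \ref{persistence}, Theorem \ref{properties}(a),(b), and Proposition \ref{transition} apply. This determines $\Gamma$. The construction then continues as long as $\Omega^{(j)}$ is nonempty, and all the domains $\Omega_t$ are $\alpha$-pinched. We have $T_j \geq T_*$, and $\Omega_t \subset K_t$ is empty for $t > n^2\alpha^{-3} \ell^2$. So the construction ends with the empty domain after at most $n^2\alpha^{-3} \ell^2 T_*^{-1} = C (\ell H_1)^2$ surgeries. Statement (i) holds by construction. Statements (ii) and (iv) follow from Theorems \ref{properties} and \ref{persistence}. A point as in (iii) lies on a closed ball of radius $\alpha H_1^{-1}$ contained in $\Omega_{t_j-}$, so (iii) follows from Proposition \ref{transition}(b). Statement (v) is Lemma \ref{sandwich}.

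\section{Proof of the Hessian estimate (Proposition \ref{hessian})}

\label{proof.hessian}

The first assertion is trivial if $k=n$, so let $k<n$. We use an argument of Huisken \cite{Huisken}. By compactness, the supremum of $|A|^2/H^2$ over all ancient solutions is attained at the origin of a normalized one. Recall that
\[(\partial_t-\Delta) \frac{|A|^2}{H^2} = \frac{2}{H} \Big\langle \nabla H,\nabla \frac{|A|^2}{H^2} \Big\rangle - \frac{2}{H^4} \, |H \nabla A - \nabla H \otimes A|^2.\]
The strong maximum principle gives $H \nabla A = \nabla H \otimes A$ near the origin. At a point where $\nabla H \neq 0$, the Codazzi equations would force $A$ to have rank one, which is impossible since $k<n$. Hence $\nabla A=0$ near the origin. By Simons' identity, the nonzero principal curvatures are all equal, and there are at least $n-k+1$ of them. Thus $|A|^2 \leq \frac{1}{n-k+1} H^2$ on every ancient solution. The Cauchy-Schwarz inequality now gives $\lambda_{k+1}+\hdots+\lambda_n \leq \sqrt{\frac{n-k}{n-k+1}} \, H \leq (1-\frac{1}{2n}) H$, as claimed.

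Together with Theorem \ref{ancient}, this shows that every ancient solution is $\frac{1}{2n}$-pinched. So the normalized ancient solutions belong to a compact family which does not depend on $\alpha$. For any smooth flow with $H>0$, differentiating the identity $Du = -\nu/H$ gives
\[-H \, D^2 u(V-aH\nu,V-aH\nu) = A(V,V) + 2a \nabla_V H + a^2 \partial_t H\]
for all tangent vectors $V$ and all $a \in \R$. On a normalized ancient solution, the Harnack inequality therefore says that $D^2u \leq 0$ at the origin. Suppose that its trace over some $k$-plane vanishes. Then the kernel of $D^2u$ has dimension at least $k$, and meets the tangent space in dimension at least $k-1$. By Theorem \ref{ancient}, the solution is the cylinder $S^{n-k+1} \times \R^{k-1}$. But on this cylinder the kernel of $D^2u$ has dimension $k-1$, a contradiction. By compactness, there is a constant $C_0(n) \geq 1$ such that $|D^2u| \leq \frac{1}{2} C_0$ and $\tr_P D^2u \leq -2C_0^{-1}$ at the origin of every normalized ancient solution. By Theorem \ref{hk}(c), we can choose $\eta$ so that the asserted inequalities hold at every regular point of $G$.

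Next, suppose that $y_i \to x$ and $\rho(y_i) \geq c>0$. The inscribed balls at $y_i$ subconverge to a ball in $\{u \geq u(x)\}$ passing through $x$, so $x$ is regular. Hence $\rho$ is continuous. Extend $Du$ by $0$ to the singular set. The resulting vector field is continuous, and on $G$ its derivative is bounded by $C_0$ away from its zero set. It is therefore $C_0$-Lipschitz on every ball in $G$. Since $u$ is Lipschitz and the singular set has measure zero, this vector field is the gradient of $u$. This completes the proof.

\section{Proof of Proposition \ref{local}}

We first record how to find a point of bounded curvature near a given boundary point.

\begin{lemma}
\label{sliding}
Suppose that $\{u \geq t\}$ contains a ball of radius $R$, and that a point $y$ with $u(y)=t$ has distance at most $d$ from this ball. If $d \leq b \leq \frac{R}{2}$, then there is a regular point $z$ with $u(z)=t$, $H(z) \leq \frac{n}{b}$, and $|z-y| \leq 4\sqrt{bd}$.
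\end{lemma}

\textbf{Proof.}
Assume that the ball is centered at the origin, and let $e = y/|y|$. Let $z = (R-b)e+\xi$ be a point of $\{u=t\}$ closest to $(R-b)e$. Then $b \leq |\xi| \leq b+d$. By Theorem \ref{hk}(a), $z$ is regular and $H(z) \leq \frac{n}{b}$. The inequality $|z| \geq R$ gives $2(R-b) \langle \xi,e \rangle \geq 2(R-b)b-3bd$, hence $\langle \xi,e \rangle \geq b-\frac{3}{2} d$. Therefore $|z-Re|^2 = |\xi-be|^2 \leq 6bd$, and the assertion follows. \\

To prove (a), we may assume $R=1$. Let $t'=u(y)$. By comparison with spheres, $\{u \geq t'\}$ contains a ball of radius at least $\frac{1}{2}$ at distance at most $C\kappa$ from $y$. We distinguish two cases, according to a small constant $\hat{t} = \hat{t}(n,\alpha,\beta)$ which is determined in the first case.

\textit{Case 1:} Suppose that $t' \leq \hat{t}$. Let $y_0$ be a point of $\partial \Omega$ closest to $y$, so that $|y-y_0| \leq \sqrt{2nt'}$. Lemma \ref{sliding}, applied at time $0$ with $b=\frac{1}{4}$, gives a point $z \in \partial \Omega$ with $H(z) \leq 4n$ and $|z-y_0| \leq C (\kappa+\hat{t}^{1/2})^{1/2}$. The gradient bound implies $H \leq 8n$ on an intrinsic ball around $z$ of radius $c(n,\beta)$. Each point of this intrinsic ball has inner and outer balls of radius $\frac{\alpha}{8n}$. So it contains all points of $\partial \Omega$ in a Euclidean ball around $z$ of radius $c(n,\alpha,\beta)$. Thus $H(y_0) \leq 8n$ if $\hat{t}$ and $\kappa$ are small. If $t'=0$, we are done.

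Suppose that $t'>0$. Up to time $t'$, the flow avoids the outer ball at $y_0$ and the shrinking inner ball at $y_0$. Within distance $\sqrt{t'}$ of $y$, it therefore stays within distance $Ct'$ of the tangent plane at $y_0$. Moreover, $y$ has distance at most $Ct'$ from the shrunken inner ball. Lemma \ref{sliding} with $b=n\sqrt{t'}$ gives a point $z'$ with $u(z')=t'$, $\rho(z') \geq \sqrt{t'}$, and $|z'-y| \leq C (t')^{3/4}$. We apply Theorem \ref{hk}(b) at $z'$ with $r=\sqrt{t'}$, and rescale by $r^{-1}$. If $\hat{t}$ is small, we obtain a smooth flow in a backward parabolic neighborhood of $y$ of definite size, with bounds for all derivatives of the curvature. The height $h$ over the tangent plane at $y_0$ solves the heat equation along this flow, and $|h| \leq Cr$. Interior estimates give $|\nabla h|+|\nabla^2 h| \leq Cr$ at $y$. Since $|\nabla^2 h| = |A| \sqrt{1-|\nabla h|^2}$, we get $|A| \leq Cr$. In the original scale, this means $|A(y)| \leq C$.

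\textit{Case 2:} Suppose that $t' \geq \hat{t}$. Lemma \ref{sliding} gives a point $z$ with $u(z)=t'$, $H(z) \leq 4n$, and $|z-y| \leq C\sqrt{\kappa}$. We apply Theorem \ref{hk}(b) at $z$ with $r = \min\{\frac{1}{4n},\hat{t}^{1/2}\}$. If $\kappa$ is small, we conclude that $y$ is regular and $H(y) \leq Cr^{-1}$.

In both cases, the bound for $H(y)$ does not depend on $\kappa$. So (a) holds if $\kappa$ is small enough.

To prove (b), let $x$ be a regular point, and assume $H(x)=1$. Applying (a) to the inscribed ball at $x$, we see that the flow is smooth with $|A| \leq C$ in $B_{\kappa\alpha}(x) \times [0,u(x)]$. If $u(x) \geq 1$, the claim follows from the interior estimates of Ecker and Huisken \cite{EH}. If $u(x) \leq 1$, we use that $|\nabla A| \leq C$ in this ball at time $0$. The same maximum principle argument then gives $|\nabla A| \leq C$ in a smaller ball (see \cite{BH}, Lemma 4.1). Applied with the weights $t^m |\nabla^{m+1} A|^2$, it gives $|\nabla^{m+1} A| \leq C_m t^{-m/2}$ for all $m$. This completes the proof.

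\section{Proof of Proposition \ref{transversality}}

\label{proof.transversality}

The local step is a quantitative form of Sard's theorem. Since we allow affine perturbations, $C^{1,1}$ regularity is enough.

\begin{lemma}
\label{sard}
Let $v$ be a $C^{1,1}$ function on the closed unit ball in $\R^{n+1}$ with $|D^2 v| \leq 2C_0$, and let $\varepsilon \in (0,1)$. Then there is a pair $(a,q) \in \R \times \R^{n+1}$ of norm at most $\varepsilon$ such that $\tilde{v} = v-a-\langle q,x \rangle$ satisfies $|\tilde{v}|+|D\tilde{v}| \geq c(n) \, \varepsilon^{n+2}$ on the ball.
\end{lemma}

\textbf{Proof.}
The map $\Phi(x) = (v(x)-\langle Dv(x),x \rangle,Dv(x))$ takes values in $\R^{n+2}$ and has Lipschitz constant at most $4C_0$. For $d<1$, the $d$-neighborhood of its image can be covered by $Cd^{-n-1}$ balls of radius $Cd$, so it has volume at most $Cd$. If $d$ is a small multiple of $\varepsilon^{n+2}$, this neighborhood omits some point $(a,q)$ of norm at most $\varepsilon$. Since $\Phi-(a,q) = (\tilde{v}-\langle D\tilde{v},x \rangle,D\tilde{v})$, we obtain $|\tilde{v}|+2|D\tilde{v}| \geq d$. \\

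We globalize as in \cite{Donaldson}. Choose a maximal $1$-separated subset of $S$, and divide it into $J=J(n)$ classes, each of which is $5$-separated. The unit balls around these points cover $S$. We modify $u-b$ in $J$ steps. In step $m$, we apply Lemma \ref{sard} with $\varepsilon=\varepsilon_m$ to the current function on the unit ball around each point of the $m$-th class. We multiply the resulting affine functions by translates of a fixed cutoff function which equals $1$ on $B_{3/2}$ and is supported in $B_2$, and subtract them. Their supports are disjoint, so step $m$ changes the function by at most $C(n) \varepsilon_m$ in $C^3$.

We choose $\varepsilon_1 \gg \varepsilon_2 \gg \hdots \gg \varepsilon_J$, depending only on $n$, so that the steps after step $m$ destroy at most half of the lower bound $c(n) \varepsilon_m^{n+2}$. We also require that the total perturbation $\psi$ satisfies $\sum_{m=0}^3 |D^m \psi| \leq (4nC_0)^{-1}$, and likewise for all partial sums. In particular, the hypothesis of Lemma \ref{sard} holds in each step. We obtain
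\[|u-b-\psi|+|D(u-\psi)| \geq 2s_0 \quad \text{on $S$}\]
for some $s_0(n) \in (0,\frac{1}{4})$.

Let $\zeta$ be a cutoff function with values in $[0,1]$ which equals $1$ near $S$, is supported in the $3$-neighborhood of $S$, and has $C^3$-norm at most $C(n)$. Let $u_h$ be the convolution of $u$ with a nonnegative radial mollifier of scale $h<1$. We define
\[p = \zeta \, (u_h-u) - \psi.\]
On the support of $\zeta$, we have $|u_h-u|+|Du_h-Du| \leq 2C_0h$. Hence
\[D^2 f = (1-\zeta) D^2u + \zeta D^2u_h - D^2\psi + O(h).\]
The inequalities in Proposition \ref{hessian} define a convex set of matrices, so they hold for $(1-\zeta) D^2u + \zeta D^2u_h$. If we fix $h=h(n)$ small enough, we obtain (a), (b), and the bound for $|p|+|Dp|$. Finally, $|D^3 u_h| \leq C(n) h^{-1}$ on the support of $\zeta$, and Theorem \ref{hk}(b) gives $|D^3 u| \leq C(n,\alpha) \rho^{-1}$ at regular points of $G$. This proves (c).

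\section{Proof of Theorem \ref{properties}}

We begin with (a). By (\ref{support}), we have $T \leq \theta-p \leq T+\Lambda+\frac{1}{2}$. Hence $\Omega^+ \subset \Omega^-$ and $\{w=0\} \subset L$. Let $w(x)=0$. If $\rho(x) \leq 1$, then $\sigma(x) \leq 2(\Lambda+1)$, so $\varphi=\Lambda$ near $x$. It follows that $x \in S$, and that $w$ agrees near $x$ with the function $f$ of Proposition \ref{transversality}. If $\rho(x)>1$, then $x$ is regular, and $|Dw(x)| \geq 1-\frac{1}{2}-|D\theta| \geq \frac{1}{4}$. In both cases, $w$ is smooth near $x$ and
\begin{equation}
\label{regular.value}
|Dw(x)| \geq s_0.
\end{equation}
This proves (a).

We next prove (c). As above, $\varphi(x)=\Lambda$, and so $u(x) \geq \Lambda-1$. By (\ref{core}), the ball $B_{10R}(x)$ lies in $G$, and $w=f$ on it. Put $m = |Dw(x)| \in [s_0,2R]$. The principal curvatures of $\partial \Omega^+$ at $x$ are the eigenvalues of $-m^{-1} D^2w$ on the tangent space. By Proposition \ref{transversality}(a),
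\[\frac{1}{2C_0m} \leq \lambda_1^++\hdots+\lambda_k^+ \leq H^+ \leq \frac{2nC_0}{m} \leq H_2.\]
Moreover, $|w(y)-\langle Dw(x),y-x \rangle| \leq C_0 |y-x|^2$ on $B_{10R}(x)$. So the inscribed radius and the outer radius at $x$ are at least $\frac{m}{2C_0} \geq \frac{1}{4C_0^2H^+}$. Since $\alpha \leq (4nC_0^2)^{-1}$, the $\alpha$-pinching inequalities follow.

If $x \notin \supp p$, then $\partial \Omega^+$ is a level set of $u$ near $x$. As $x \in G$, Theorem \ref{hk}(b) gives the gradient bound. If $x \in \supp p$, then $s_0 \leq m \leq 12C_0$ by (\ref{support}). Since $x \in S$ or $\rho(x)>1$, we also have $|D^3w(x)| \leq C(n,\alpha)$. Hence $|\nabla A^+| \leq C(n,\alpha)$, while $H^+ \geq (24C_0^2)^{-1}$. In neither case does the constant depend on $R$. This proves (c).

It remains to prove (b); compare \cite{BSW}. Consider the function $F = (u+p)/\theta$ on $\Omega$. It vanishes on $\partial \Omega$, it is positive in the interior, and $\Omega^+ = \{F \geq 1\}$. Let $W = \{F \leq 1\}$. By (\ref{regular.value}), $F$ is smooth and has no critical points near $\partial W$. Let $Z$ be the set of points of $W$ near which $F$ is not smooth, or at which $DF=0$. This is a compact subset of the interior of $W$.

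We claim that each point $x \in Z$ lies in $G$, and that $\varphi=\Lambda$ near $x$. This is known if $x \in \supp p$. Otherwise, $x$ is singular or $Du = F \, D\theta$ at $x$. In either case, $\rho(x) \leq |D\theta(x)| < H_3^{-1}$ by (\ref{cutoff}). The definition of $T$ gives $u(x)>T$, so $x \in L$. Therefore $\varphi=\Lambda$ near $x$. This in turn implies $\rho(x)=0$, and so $x \in G$.

Consequently, $F$ is of class $C^{1,1}$ near $Z$, and $\tr_P D^2F \leq -c<0$ there for every $k$-plane $P$. We mollify $F$ near $Z$ at a sufficiently small scale, using a cutoff function as in Section \ref{proof.transversality}, and then make a $C^2$-small perturbation. The result is a Morse function $\tilde{F}: W \to [0,1]$ which agrees with $F$ near $\partial W$. All its critical points lie close to $Z$, and $\tr_P D^2\tilde{F}<0$ at these points for every $k$-plane $P$. So the critical points of $-\tilde{F}$ have index at most $k-1$. By Morse theory, $\Omega$ is obtained from $\Omega^+$ by attaching handles of index at most $k-1$. Since the flow is smooth on $[0,T]$, the domain $\Omega^-$ is diffeomorphic to $\Omega$. This completes the proof.

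\section{Proof of Proposition \ref{transition}}

Let $x \in L$. If $\rho(x) \leq \Lambda$, then $\sigma_0(x) \geq \rho(x)$. Otherwise, we apply Proposition \ref{local}(a) to the inscribed ball at $x$ of radius $R = \alpha\rho(x)$. Since $2\Lambda \leq \kappa R^2$, every $y \in L$ with $|y-x| \leq \kappa R$ has $\rho(y) \geq \kappa R$. Hence $\sigma_0(x) \geq \kappa\alpha \rho(x)$. This proves (a).

To prove (b), let $y$ be a point of the ball. If $y \notin L$, then $w(y)>0$, and $y$ is an interior point of both domains. If $y \in L$, then Proposition \ref{local}(a) gives $\rho(y) \geq \kappa\alpha \, e^{3\Lambda^2}$. By (a) and (\ref{support}), both $\varphi$ and $p$ vanish near $y$. So $w=u-T$ near $y$.

We now prove (c), working in the rescaled picture. By (a) and (\ref{cutoff}), we have $|D^m\theta(x)| \leq C\Lambda^{-1}\tau$ for $m=1,2,3$. Moreover, $\bar{t} := u(x) = \theta(x) \geq \tau$, and $H(x) \leq R$. Proposition \ref{local}(b) gives $|\nabla^{m+1}A| \leq C\tau^{-m/2}$ at $x$ for $0 \leq m \leq 3$. Choose coordinates $(\xi,z) \in \R^n \times \R$ centered at $x$, with the $z$-axis in the direction of $\nu$. Near $x$, we write $\{u \geq t\} = \{z \leq v(\xi,t)\}$. By the equation for graphs, $\partial_t^a D^b v$ is, for $a \geq 1$, a sum of terms $c(Dv) * D^{m_1}v * \hdots * D^{m_r}v$ with $m_i \geq 2$ and $\sum_i (m_i-1) = 2a+b-1$. For $a \geq 1$ and $a+b \leq 3$, we obtain
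\[|\partial_t^a D^b v| \leq C \tau^{-\frac{1}{2}(2a+b-3)_+}, \qquad |\partial_t D^2 v| \leq C (1+|\nabla^2A|)\]
at the point $(0,\bar{t})$.

Near $x$, the sets $\{u \geq \bar{t}\}$ and $\Omega^+$ are given by $F \leq 0$ and $F^+ \leq 0$, where
\[F = z-v(\xi,\bar{t}), \qquad F^+ = z-v(\xi,\theta(\xi,z)).\]
A derivative of $F^+-F$ of order $m \leq 3$ at $x$ is a sum of products of $\partial_t^a D^b v$ with $a$ factors that are derivatives of $\theta$, where $a \geq 1$ and $a+b \leq m$. Such a product is bounded by $C\Lambda^{-1} \tau^{a-\frac{1}{2}(2a+b-3)_+}$. This is at most $C\Lambda^{-1}\tau$ unless $(a,b)=(1,2)$. That term occurs only for $m=3$, and it is bounded by $C\Lambda^{-1}\tau (1+|\nabla^2A|)$. The normal and the second fundamental form are smooth functions of the $2$-jet of a defining function, and $\nabla A$ is a smooth function of the $3$-jet. The jets in question are bounded, and $|DF(x)|=1$. From this, (c) follows.

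\section{Proof of the Canonical Neighborhood Theorem (Theorem \ref{canonical})}

\label{proof.canonical}

Consider a blow-up sequence, not necessarily normalized. We usually suppress the index $i$. At the scale $s=s_i$, the $l$-th surgery acts like an additional period of mean curvature flow. To account for this, we put
\[\vartheta_l = T_l + g(\sigma_l(x_i)+s) + \Lambda^{-1/2}, \qquad 0 \leq l<j.\]
By (\ref{cutoff}), we have $|\theta_l(y)-\vartheta_l| \leq C(|y-x_i|+s)$ for all $y$. If $|y-x_i| \leq Rs$ and $\sigma_l(y) \geq s/R$, then $\sigma_l(y)$ and $\sigma_l(x_i)+s$ are comparable, and we obtain the much better estimate
\begin{equation}
\label{fine}
|\theta_l(y)+\Lambda^{-1/2}-\vartheta_l| \leq C(n,R) \, \Lambda^{-1}.
\end{equation}

From now on, we move $x_i$ to the origin, and rescale lengths by $s^{-1}$ and the quantities $u_l$, $\theta_l$, $p_l$, $T_l$, $\vartheta_l$, $\bar{t}_i$ by $s^{-2}$. Let $\tau = T_* s^{-2}$, so that $\tau \to 0$. We define $a_j = -\bar{t}_i$ and $a_l = a_{l+1}-\vartheta_l$ for $l<j$, and we put $a_{j+1}=\infty$. For $a_0 \leq t \leq 0$, let
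\[\K_t = \{u_l \geq t-a_l\} \quad \text{if $a_l \leq t<a_{l+1}$.}\]
Then $\K_0=X_i$. The sets $\K_t$ move by level set flow, except at the jump times $a_1,\hdots,a_j$, which are at least $\tau$ apart. Since $\vartheta_l \geq T_l$, we have $a_0 \to -\infty$. For the same reason, if $t_i \leq 0$ is any bounded sequence, then the sets $\K_{t_i}$ again come from a blow-up sequence.

Uniformly in $l<j$ and on bounded sets, we have $\theta_l-p_l = \vartheta_l+o(1)$. Therefore,
\begin{equation}
\label{crude}
u_l \geq \vartheta_l-o(1) \ \text{ on $\Omega^{(l+1)}$}, \qquad u_l = \vartheta_l+o(1) \ \text{ on $\partial \Omega^{(l+1)}$.}
\end{equation}
Combining (\ref{crude}) with the comparison with spheres, we obtain a substitute for monotonicity:

\begin{itemize}
\item[($\star$)] Let $B'$ and $B$ be fixed concentric balls, with $B'$ smaller than $B$. There is an $\varepsilon>0$ such that the following holds for large $i$. If $B \subset \K_t$ and $a_l \leq t$, then $a_l+u_l \geq \min\{t,a_{l+1}\}+\varepsilon$ on $B'$. In particular, $B' \subset \K_{t'}$ for all $t' \leq t$.
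\end{itemize}

\begin{lemma}
\label{local.limit}
Let $t_i \leq 0$ be bounded, and let $z_i \in \partial \K_{t_i}$ be regular points such that $z_i \to z$ and $H(z_i)$ is bounded. After passing to a subsequence, there are a cylinder $Z$ centered at $z$ and a number $r>0$ with the following properties:
\begin{itemize}
\item[(a)] For $t \in [-r,0]$, the set $\K_{t_i+t} \cap Z$ is the subgraph of a function $v_i(\cdot,t)$ with uniformly bounded $C^3$-norm. These functions converge in $C^2$, uniformly in $t$, to a smooth solution of mean curvature flow.
\item[(b)] If $a_{l+1} \in [t_i-r,t_i]$ and $y \in \partial \Omega^{(l+1)} \cap Z$, then $\rho_l(y) \geq r$, $y \notin \supp p_l$, and $\vartheta_l-o(\tau) \leq u_l(y)<\vartheta_l$.
\end{itemize}
The number $r$ and the size of $Z$ depend only on $n$, $\alpha$, $\beta$, and the bound for $H(z_i)$.
\end{lemma}

\textbf{Proof.}
We may assume that inscribed balls of a fixed radius at $z_i$ converge to a ball $B$ with $z \in \partial B$. We apply ($\star$) to balls slightly smaller than $B$. By Proposition \ref{local}, there is a fixed neighborhood of $z$ in which $\partial \K_t$ is smooth and satisfies $|A|+|\nabla A| \leq C$ for all $t \leq t_i$. If $a_{l+1} \leq t_i$ and $y \in \partial \Omega^{(l+1)}$ lies in this neighborhood, then (\ref{crude}), ($\star$), and Proposition \ref{local}(a) also give $\rho_l(y) \geq c$. By (\ref{support}), we have $y \notin \supp p_l$, so $u_l(y)=\theta_l(y)$. By Proposition \ref{transition}(a), the estimate (\ref{fine}) applies at $y$. After rescaling, it gives $0<\vartheta_l-u_l(y) \leq 2\Lambda^{-1/2} s^{-2} = o(\tau)$. This proves (b).

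Each point of $\partial \K_t$ near $z$ has an outer ball of definite radius. For large $i$, this ball is disjoint from any given compact subset of the interior of $B$. So, in a small cylinder $Z$ around $z$ whose axis is normal to $\partial B$, the normal of $\partial \K_t$ is close to the axis. The bottom of $Z$ lies in $B$. Thus $\K_t \cap Z$ is the subgraph of a function with small slope, as long as the graph does not reach the top of $Z$. At time $t_i$, the graph passes through $z_i$. Between jumps, it moves with bounded speed. By (b), each point of the graph just after a jump lies on the graph at a time $o(\tau)$ before the jump, so each jump has size $o(\tau)$. There are at most $r/\tau+1$ jumps in $[t_i-r,t_i]$. Hence, if $r$ is small, the graph stays inside $Z$, and
\[v_i(\xi,t)-v_i(\xi,t') = \int_{t'}^t \Big( \Delta v_i - \frac{D^2v_i(Dv_i,Dv_i)}{1+|Dv_i|^2} \Big) + o(1)\]
uniformly for $-r \leq t' \leq t \leq 0$. In view of the $C^3$ bound, a subsequence converges in $C^2$, uniformly in $t$, to a classical solution of the equation. This solution is smooth by parabolic regularity, after shrinking $Z$ and $r$. \\

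The next two lemmas adapt arguments of White \cite{White2} and Haslhofer-Kleiner \cite{HK1}. We use Hamilton's strong maximum principle \cite{Hamilton1} in the following local form: if $\gamma \geq 0$ and the tensor $A+\gamma H \operatorname{id}$ is nonnegative along a smooth mean curvature flow in a backward parabolic neighborhood, then its kernel at the final time is invariant under parallel transport.

\begin{lemma}
\label{convexity}
The limit flow in Lemma \ref{local.limit} satisfies $A \geq 0$.
\end{lemma}

\textbf{Proof.}
Let $-\gamma \geq -\frac{1}{\alpha}$ be the infimum of $\liminf_{i \to \infty} \lambda_1(0)$ over all normalized blow-up sequences. A point of a limit flow at which $H>0$ gives rise to a normalized blow-up sequence. At a point where $H=0$, we have $A=0$. So every limit flow satisfies $\lambda_1 \geq -\gamma H$, and it suffices to show $\gamma \leq 0$.

By a diagonal argument, the infimum is attained. Lemma \ref{local.limit} then yields a limit flow with $H=1$ and $\lambda_1=-\gamma$ at the origin at time $0$. If $\gamma>0$, the eigenspace of $\lambda_1$ is parallel at that time. Hence the sectional curvature $\lambda_1\lambda_n$ vanishes. This is impossible, since $\lambda_1<0<\lambda_n$. \\

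\begin{lemma}
\label{slice}
Consider a blow-up sequence such that $\dist(\cdot,\R^{n+1} \setminus X_i)$ converges locally uniformly to a function $d$, where $d \equiv \infty$ is allowed. Let $U$ be a connected component of $\{d>0\}$. Then $U$ is convex. Moreover, if $z_i \in \partial X_i$ and $z_i \to z \in \partial U$, then $z_i$ is regular for large $i$, and $H(z_i)$ is bounded.
\end{lemma}

\textbf{Proof.}
We may assume that $d$ is finite, so that $d$ is the distance function of the set $\{d=0\}$. Call a point $z \in \partial U$ good if, for some $R>0$, the set $U$ contains a ball of radius $R$ at distance less than $\frac{1}{2}\kappa R$ from $z$. At a good point, the last assertion follows from Proposition \ref{local}(a). By Lemmas \ref{local.limit} and \ref{convexity}, near a good point both $\{d>0\}$ and $U$ coincide with the region below the graph of a smooth concave function.

Let $y \in U$, and let $z$ be a closest point of $\partial U$. Then $z$ is good, so $d$ vanishes on the tangent plane of $\partial U$ near $z$. Hence, near $y$, the function $d$ is bounded from above by the distance from this plane, with equality at $y$. Since $y$ is arbitrary, $d$ is concave along every line segment in $U$. For fixed $y_0 \in U$, the set of points $y \in U$ such that the segment from $y_0$ to $y$ lies in $U$ is therefore both open and closed in $U$. So $U$ is convex.

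It remains to show that every point $z \in \partial U$ is good. Let $U'$ be the open tangent cone of $U$ at $z$. It suffices to show that $U'$ is a half-space. We recenter the blow-up sequence at $z$ and replace $s_i$ by $\varepsilon_i s_i$, where $\varepsilon_i \to 0$ sufficiently slowly. After passing to a subsequence, we obtain a blow-up sequence for which $U'$ plays the role of $U$. Choose a good point $z' \in \partial U'$, for instance a closest boundary point to some point of $U'$.

Suppose that $H(z')>0$. Then $z'$ is not the vertex, and the radial direction $e$ lies in the kernel of $A$. By Lemmas \ref{local.limit} and \ref{convexity} and the strong maximum principle, this kernel is parallel near $z'$. Hence $(\nabla_V A)(e,\cdot)=0$ for all $V$, and the Codazzi equations give $\nabla_e H=0$. This is impossible, because $H$ is homogeneous of degree $-1$ on a cone. Therefore $H(z')=0$. The inscribed radii at the approximating points then tend to infinity, so $U'$ contains a half-space. Being a proper convex cone, $U'$ is a half-space. \\

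We now prove Theorem \ref{canonical}. Assume that the blow-up sequence is normalized.

\textit{Step 1: Construction of the ancient solution.} By ($\star$), we may assume that a fixed open ball $B$ is contained in $\K_t$ for all $t \leq 0$. After passing to a subsequence, the functions $\dist(\cdot,\R^{n+1} \setminus \K_q)$ converge for each rational $q<0$. Let $V_q$ be the component containing $B$ of the set where the limit is positive. For $t \leq 0$, let $U_t$ be the interior of $\bigcap_{q<t} V_q$. By Lemma \ref{slice}, these sets are convex.

Let $t_i \to t$ with $t_i \leq 0$. Consider any subsequence along which the distance functions of $\K_{t_i}$ converge, and let $U$ be the corresponding component containing $B$. We claim that $U=U_t$. By ($\star$), we have $U \subset U_t$. If $z \in \partial U$, then Lemmas \ref{slice} and \ref{local.limit} show that the distance from $z$ to the complement of $V_q$ tends to $0$ as $q \nearrow t$. So $z \notin U_t$. Since $U_t$ is connected, the claim follows.

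The claim holds for arbitrary sequences $t_i \to t$. By a diagonal argument, the convex sets $U_t$ therefore depend continuously on $t$. By Lemmas \ref{slice} and \ref{local.limit}, $\K_{t_i}$ converges to $\bar{U}_t$ in $C^2$ near each point of $\partial U_t$, and the curvature of $\partial U_t$ is locally bounded in space-time. By Lemma \ref{local.limit}, $\partial U_t$ is a smooth mean curvature flow in a backward parabolic neighborhood of each of its points, and the size of this neighborhood is locally uniform. So $\partial U_t$ is a smooth mean curvature flow for $t \leq 0$, with $H(0,0)=1$. The inner and outer balls and the inequality $\lambda_1+\hdots+\lambda_k \geq \alpha H$ pass to the limit. In particular, $H$ can vanish at a point of $\partial U_t$ only if $U_t$ is a half-space. If some $U_t$ were a half-space or all of $\R^{n+1}$, comparison with large spheres would give $U_0=U_t$, which is false. Thus $\bar{U}_t$ is a normalized ancient solution.

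\textit{Step 2: There is nothing else in the limit.} Suppose that $t_i \to t$, $y_i \in \K_{t_i}$, and $y_i \to y \notin \bar{U}_t$. By Theorem \ref{ancient}, the point $y$ lies on $\partial U_{t''}$ for some $t''<t$. If $t' \in (t'',t)$ is close to $t''$, then $y$ lies in the open outer ball of radius $\frac{\alpha}{H}$ at the closest point of $\partial U_{t'}$. Choose $l$ so that $a_l \leq t'<a_{l+1}$, and put $t_i' = \min\{t',a_l+u_l(y_i)\}$. Then $y_i \in \K_{t_i'}$, and $t_i' \to t'$ by (\ref{crude}). By Step 1, the ball above is a limit of outer balls of $\K_{t_i'}$. So $y_i \notin \K_{t_i'}$ for large $i$, a contradiction.

We have shown that
\begin{equation}
\label{convergence}
\K_{t_i} \to \bar{U}_t \quad \text{in $C^2_{loc}$ whenever $t_i \to t$.}
\end{equation}
The case $t=0$ gives both assertions of Theorem \ref{canonical}.

\section{Proof of Proposition \ref{improvement}}

\label{proof.improvement}

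We keep the notation of Section \ref{proof.canonical}. It suffices to consider a subsequence for which (\ref{convergence}) holds. In this section, $r$, $C$, $N_1$, and $N_2$ denote constants which depend only on $n$ and $\alpha$, and not on $\beta$.

By Theorem \ref{hk}(b), applied to the ancient solution, and by (\ref{convergence}), there is a constant $r$ such that $\partial \K_t$ is smooth with $|A| \leq C$ in $\bar{B}_r(0) \times [-r^2,0]$ for large $i$. By Proposition \ref{local}(b), $|\nabla A|$ is bounded there by a constant which depends on $\beta$. To remove this dependence, we carry the usual derivative estimate across the jumps. A jump may increase $|\nabla A|$ by a small multiple of $\tau |\nabla^2 A|$, so we include a term of second order which is reset to zero at each jump.

For $a_l \leq t<a_{l+1}$, let $\omega(t) = \min\{t-a_l,\tau\}$. For large $i$, we have $\omega \leq 1$ and $\omega |\nabla A|^2 \leq 1$. Write $\Box = \partial_t-\Delta$ and $P = |\nabla A|^2+\omega |\nabla^2A|^2$. Between jumps, the standard evolution equations give
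\begin{align*}
\Box |A|^2 &\leq -2|\nabla A|^2+C, \\
\Box |\nabla A|^2 &\leq -2|\nabla^2A|^2+C|\nabla A|^2, \\
\Box |\nabla^2A|^2 &\leq -2|\nabla^3A|^2+C|\nabla^2A|^2+C|\nabla A|^4.
\end{align*}
Since $0 \leq \omega' \leq 1$, it follows that
\begin{align*}
\Box P &\leq -|\nabla^2A|^2-2\omega |\nabla^3A|^2+CP, \\
\Box (\omega |\nabla A|^2) &\leq -2\omega |\nabla^2A|^2+C|\nabla A|^2.
\end{align*}
Fix a smooth function $\zeta(x,t)$ with values in $[0,1]$ which equals $1$ at $(0,0)$, and which vanishes near $\{|x|=r\}$ and near $\{t=-r^2\}$. Using the inequality $|\nabla P|^2 \leq 4P (|\nabla^2A|^2+\omega|\nabla^3A|^2)$, we obtain $\Box(\zeta^2P) \leq CP$. If we choose first $N_1$ and then $N_2$ large, the function
\[Q = \zeta^2P + N_1 \, \omega |\nabla A|^2 + N_2 |A|^2\]
satisfies $\Box Q \leq C$ between jumps. Moreover, $Q \leq C$ wherever $\zeta=0$.

Now let $a_{l+1} \in [-r^2,0]$ be a jump time, and let $y \in \partial \Omega^{(l+1)} \cap B_r(0)$ be a point with $\zeta(y,a_{l+1}) \neq 0$. We apply Lemma \ref{local.limit}(b), whose conclusion is uniform in $y$ and $l$ by compactness. The point $y$ lies on $\partial \K_{t'}$, where $t' = a_l+u_l(y)$ satisfies $a_{l+1}-o(\tau) \leq t'<a_{l+1}$. Since $u_l(y) \geq T_l \geq \tau$, we have $\omega(t')=\tau$, whereas $\omega(a_{l+1})=0$. Moreover, $\zeta(y,a_{l+1}) = \zeta(y,t')+o(\tau)$. Proposition \ref{transition}(c) applies at $y$, and $\Lambda \to \infty$. Evaluating the right hand side at $(y,t')$, we obtain
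\begin{align*}
Q(y,a_{l+1})
&\leq \zeta^2 |\nabla A|^2 + N_2|A|^2 + o(\tau) \, (1+\zeta^2 |\nabla^2A|) \\
&\leq \zeta^2 (|\nabla A|^2+\tau|\nabla^2A|^2) + N_2|A|^2 + \tau \\
&\leq Q(y,t')+\tau
\end{align*}
for large $i$. There are at most $r^2/\tau+1$ jumps in $[-r^2,0]$. Applying the maximum principle between consecutive jumps, we conclude that $Q \leq C+Cr^2+r^2+\tau$ throughout. Since $|\nabla A|^2(0,0) \leq Q(0,0)$, this completes the proof of Proposition \ref{improvement}.

\end{document}
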